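# The sharp rate of equidistribution for derivatives of iterated rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational map of degree $d\ge2$. For every $m\ge1$ and every $a\in\mathbb C^*$, we prove that the solutions of $(f^n)^{(m)}=a$ equidistribute towards the equilibrium measure at the rate $O(nd^{-n})$ for $C^2$ test functions. There is no exceptional set, and the rate is sharp. We also treat $a=0$, and obtain the same upper bound for periodic points.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge 2$, with equilibrium measure $\mu$. For $m\ge1$ and $d^n>m$, let $D_{n,m}$ be the degree of the rational function $(f^n)^{(m)}$. Then $d^n-m\le D_{n,m}\le (m+1)d^n$, and $D_{n,m}=d^n-m$ for polynomials. For $a\in\mathbb C$ put
$$\mathcal E_{n,m}(a,\phi)=\sum_{(f^n)^{(m)}(z)=a}\phi(z)-D_{n,m}\int\phi\,d\mu ,$$
where solutions $z\in\hat{\mathbb C}$ are counted with multiplicity. Equidistribution means that $\mathcal E_{n,m}(a,\phi)=o(d^n)$ for all continuous $\phi$.

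**Previous results.** The following are known for polynomials.

- Gauthier and Vigny [GV1] proved equidistribution for $m=1$ and $a$ outside a polar set. They remarked that this extends, at least partially, to rational maps.
- Okuyama [O1] proved it for $m=1$ and all $a\ne0$, and Okuyama and Vigny [OV] for all $m$ and all $a\neq0$. Okuyama [O2] treated $a=0$ when $f$ has no finite exceptional point. These statements give no rate.
- The best known rate is due to Okuyama [O3, Theorem 4.1]: $\mathcal E_{n,1}(a,\phi)=O(n^2)$ for $\phi\in C^2$ and $a$ outside a polar set. A higher-order version is announced there.

We remove the polar set from the quantitative statement, replace $n^2$ by the optimal $n$, and treat all orders and all rational maps. Let $\mathcal S$ be the finite set of superattracting periodic points of $f$, and let $\mathcal S_0=\mathcal S\setminus\{\infty\}$.

**Theorem A.** *Let $f$ be a rational map of degree $d\ge2$ and let $m\ge1$. There is $C=C(f,m)$ such that the following hold whenever $d^n>m$ and $\phi\in C^2(\hat{\mathbb C})$.*

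1. *For every $a\in\mathbb C^*$,*
$$|\mathcal E_{n,m}(a,\phi)|\le C\big(n+\big|\log|a|\big|\big)\|\phi\|_{C^2}.$$
2. *For $a=0$,*
$$\Big|\mathcal E_{n,m}(0,\phi)-\sum_{s\in\mathcal S_0}\big\langle (f^n)^*\delta_s-d^n\mu,\phi\big\rangle\Big|\le Cn\|\phi\|_{C^2}.$$

By (2) and the equidistribution of preimages [L, FLM], the zeros of $(f^n)^{(m)}$ equidistribute exactly when $f$ has no finite exceptional point. If $\mathcal S_0=\emptyset$, they do so at the rate $O(nd^{-n})$.

**Theorem B (sharpness).** *Let $f$ be a polynomial with filled Julia set $K$. Fix $m\ge1$ and $a\in\mathbb C^*$.*

1. *If $K$ has nonempty interior, there is $\phi\in C^\infty(\hat{\mathbb C})$ with $\mathcal E_{n,m}(a,\phi)\ge mn\log d-O(1)$.*
2. *If $\partial K$ has zero area and $f$ has no Siegel disc, then for every $\phi\in C^2(\hat{\mathbb C})$,*
$$\mathcal E_{n,m}(a,\phi)=-\frac{mn\log d}{2\pi}\int_K\Delta\phi\,dA+o(n).$$

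The case $m=1$, $a=1$ also controls periodic points. For these, de Thélin, Dinh and Kaufmann [DDK] proved an exponential rate, and Gauthier and Vigny [GV2] the rate $(nd^{-n})^{1/2}$ for $C^1$ test functions. For $C^2$ test functions, Okuyama [O3] obtained $O((\eta/d)^n)$ for every $\eta>1$, under a hypothesis known for unicritical polynomials and topological Collet–Eckmann maps.

**Theorem C.** *For every rational map $f$ of degree $d\ge2$ there is $C$ such that, for all $n\ge1$ and $\phi\in C^2(\hat{\mathbb C})$,*
$$\Big|\sum_{f^n(z)=z}\phi(z)-(d^n+1)\int\phi\,d\mu\Big|\le Cn\|\phi\|_{C^2}.$$
*Moreover, the rotation number $\theta$ of any Siegel disc or Herman ring of $f$ satisfies $|e^{2\pi iq\theta}-1|\ge e^{-Cq}$ for all $q\ge1$.*

Cremer's classical bound is $e^{-Cd^q}$. For polynomials, Dudko, Luo and Zhang [DLZ] recently proved the stronger Brjuno condition, which Douady conjectured for Siegel discs of all rational maps.

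**Method.** The lemma on the logarithmic derivative bounds $(f^n)^{(m)}/(f^n)'$ from above on average. Our main estimate, Proposition 6, is the corresponding lower bound. Its source is that $f^n$ has only $O(n)$ critical values. We show that, for this reason, $f^n$ cannot be $e^{-T}$-close to a nonconstant polynomial of bounded degree on a disc, with $T\gg n$, without being close to it on a much larger disc (Proposition 5).

## 2. Notation and standard facts

Let $[x,y]=|x-y|/\sqrt{(1+|x|^2)(1+|y|^2)}\le1$ be the chordal distance. Let $L\geq 1$ be a Lipschitz constant of $f$ for this distance. Convergence and normality of meromorphic maps refer to the chordal distance. Put
$$d\sigma=\frac{dA}{\pi(1+|z|^2)^2},\qquad h^\#=\frac{|h'|(1+|z|^2)}{1+|h|^2},\qquad dd^c=\frac{\Delta}{2\pi}.$$
We write $\|\cdot\|_2$ for the norm of $L^2(\sigma)$, and $\|F\|_B=\sup_B|F|$. If $B=D(z,r)$, then $tB=D(z,tr)$. A polynomial $q$ of degree at most $k$ satisfies
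$$\|q\|_{tB}\le t^k\|q\|_B\qquad(t\ge1).\tag{1}$$
Constants $C$ and $c>0$ may change from line to line, and never depend on $n$.

**Lemma 1.** *For nonzero rational $H$, nonconstant rational $h$, $y\in\hat{\mathbb C}$ and measurable $F\ge0$,*
$$\int\Big|\frac{H'}H\Big|d\sigma\le C\deg H,\qquad \int\frac{h^\#}{[h,y]}d\sigma\le C\deg h,\qquad \|\log(1+F)\|_2\le1+\log\Big(1+\int F\,d\sigma\Big).$$

*Proof.* The function $H'/H$ is a sum of at most $2\deg H$ terms $\pm1/(z-b)$. Hence $\int(1+|z|^2)|H'/H|\,d\sigma\le C\deg H$. This gives the first bound, and the second follows after rotating $y$ to $0$. For the third, put $I=1+\int F\,d\sigma$ and use $\log(1+F)\le\log I+\sqrt{F/I}$. ∎

**Lemma 2.** *Let $B$ be a disc of radius $r$. If $F$ is holomorphic on $2B$, $|F|\le1$ there, and $\|F\|_B\ge e^{-M}$, then*
$$\Big(r^{-2}\int_B(\log|F|)^2dA\Big)^{1/2}+r^{-1}\int_B\big|\nabla\log|F|\big|\,dA\le CM.$$

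*Proof.* Take $r=1$. On $2B$, the function $-\log|F|$ is the sum of a nonnegative harmonic function and Green functions. Each summand $v$ satisfies $\|v\|_{L^2(B)}+\|\nabla v\|_{L^1(B)}\le C\inf_Bv$. This follows from Harnack's inequality if $v$ has no pole in $\frac32B$, and from the explicit formula otherwise. The infima add up to at most $M$. ∎

**Whitney covers.** Let $\rho$ be positive, bounded and 1-Lipschitz on $Z\subset\mathbb C$, and let $0<\varepsilon\le1/100$. By Vitali's lemma, $Z$ is covered by discs $B_i=D(z_i,\varepsilon\rho(z_i))$, with $z_i\in Z$, such that the discs $\frac15B_i$ are disjoint. If $4B_i$ meets $4B_l$, their radii have ratio at most $1.1$. Hence each $4B_i$ meets a bounded number of the $4B_l$.

**Capacity.** We use three facts about the logarithmic capacity of compact subsets of a fixed bounded set $V$ of diameter $R$; see [R, Chapters 3 and 5].

- **(K1)** If $\operatorname{cap}A_j\to0$ and $\operatorname{cap}A_j'\to0$, then $\operatorname{cap}(A_j\cup A_j')\to0$.
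- **(K2)** The set $\{|z-z_0|:z\in A\}$ has length at most $4\operatorname{cap}A$.
- **(K3)** If $\nu$ is a positive measure on $V$ and $\int\log\frac R{|z-\zeta|}d\nu(\zeta)\ge t>0$ on $A$, then $\operatorname{cap}A\le Re^{-t/\nu(V)}$.

Fact (K3) follows by integrating against the equilibrium measure of $A$. We say that $h_j\to Q$ *in capacity* on a disc $B$ if there are compact sets $A_j\subset\overline B$ with $\operatorname{cap}A_j\to0$ and $\sup_{B\setminus A_j}[h_j,Q]\to0$.

## 3. Convergence of rescaled iterates

This section provides a substitute for the maximum principle in the presence of poles. The first lemma adapts the uniform perfectness of Julia sets [MR, H] and its relation to capacity [P]. Diameters of image sets are chordal.

**Lemma 3.** *Let $W\subset\hat{\mathbb C}$ be a closed round disc. There are $\eta,\lambda>0$ with the following property. Let $n\ge0$, let $\beta$ be a Möbius map, and put $Z=(f^n\circ\beta)^{-1}(W)$. If $z\in Z\cap\mathbb C$ and $\operatorname{diam}\beta(D(z,2s))<\eta$, then $\operatorname{cap}(Z\cap\overline D(z,2s))\ge\lambda s$.*

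*Proof.* The preimages of a nonexceptional point of $W$ equidistribute towards $\mu$, whose support is infinite. So there is $c_0>0$ such that every $f^{-i}(W)$, $i\ge0$, contains three points at mutual distances at least $c_0$. Put $\eta=\min(\operatorname{diam}W,1/(2L))$.

We claim that, for some $\kappa\in(0,1)$, if $x\in Z$ and $\operatorname{diam}\beta(D(x,r))<\eta$, then $Z$ meets $\mathcal A=\{\kappa r<|\zeta-x|<r\}$.

Suppose that $Z$ misses $\mathcal A$, and put $B=D(x,\sqrt\kappa\, r)$. The set $f^n\beta(B)$ meets $W$, and $f^n\beta(\partial B)$ does not. Hence $f^n\beta(B)\supset W$. Let $i\in[1,n]$ be the first index for which $h=f^i\circ\beta$ satisfies $\operatorname{diam}h(B)\ge\eta$. Then $\operatorname{diam}h(B)\le1/2$. The maximum principle, after a rotation of the target, gives $\operatorname{diam}h(\partial B)\ge\eta/2$.

On $\mathcal A$, however, $h$ omits $f^{-(n-i)}(W)$, and hence three $c_0$-separated points. By the Schwarz lemma, the length of $h(\partial B)$ is at most $C(c_0)$ times the hyperbolic length of $\partial B$ in $\mathcal A$. The latter tends to $0$ with $\kappa$. This proves the claim.

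Now put $s_i=(\kappa/4)^is$ and start from $z$. At step $i\ge0$, keep each point $x$ already chosen, and add a point of $Z$ whose distance from $x$ lies in $(\kappa s_i,s_i)$. All the discs used lie in $D(z,2s)$. In the limit we get a map $\{0,1\}^{\mathbb N}\to Z\cap\overline D(z,2s)$. Sequences that first differ at step $i$ have images at distance at least $\kappa s_i-2\sum_{l>i}s_l\ge\kappa s_i/3$. The image of the uniform Bernoulli measure therefore has logarithmic energy at most $\log(1/s)+C$. ∎

A sequence of **rescaled iterates on a domain** $\Omega\subset\hat{\mathbb C}$ is a sequence
$$h_j=\alpha_j\circ f^{n_j}\circ\beta_j,$$
where $n_j\ge1$, the $\alpha_j$ and $\beta_j$ are Möbius maps, and $(\beta_j)$ is normal on $\Omega$.

**Lemma 4.** *Let $(h_j)$ be rescaled iterates on $\Omega$, and let $Q$ be a nonconstant rational function.*

(a) *If $h_j\to Q$ in capacity on a disc $B\subset\Omega\cap\mathbb C$, then $h_j\to Q$ locally uniformly on $B$.*

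(b) *If $h_j\to Q$ locally uniformly on $\Omega$ minus a finite set, then $h_j\to Q$ locally uniformly on $\Omega$.*

*Proof.* Part (b) follows from (a), using the coordinate $1/z$ near $\infty$. In (a), any locally uniform limit must equal $Q$. So it suffices to fix $z_0\in B$ and show that every subsequence has a further subsequence that is normal near $z_0$.

After extraction, $\alpha_j$ converges either uniformly to a Möbius map, or to a constant locally uniformly off one point. Call the limit $\alpha$. In both cases there is a closed round disc $W$ on which the convergence is uniform, and such that $\alpha(W)$ either is a point or does not contain $Q(z_0)$. Let $\eta$ be given by Lemma 3. Choose $r$ so small that
$$\overline D(z_0,3r)\subset B,\qquad \operatorname{diam}\beta_j(D(z_0,3r))<\eta\ \text{ for all }j,\qquad Q^{-1}(\alpha(W))\cap\overline D(z_0,3r)\subset\{z_0\}.$$

Let $Z_j=h_j^{-1}(\alpha_j(W))$, and let $A_j$ be the sets in the definition of convergence in capacity. Then $Z_j\cap\overline D(z_0,3r)\subset A_j\cup\overline D(z_0,\varepsilon_j)$ for some $\varepsilon_j\to0$. By (K1), the capacity of this set tends to $0$. Lemma 3 then shows that $Z_j$ misses $D(z_0,r)$ for large $j$.

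Fix $w\in W$. We have shown that $h_j$ omits $w_j=\alpha_j(w)$ on $D(z_0,r)$. By (K2), some circle $|z-z_0|=s_j\in(r/2,r)$ misses $A_j$. On it $[h_j,w_j]\ge c>0$, with $c$ independent of large $j$. Rotating $w_j$ to $\infty$ and applying the maximum principle gives the same bound inside the circle. By Montel's theorem, $(h_j)$ is normal on $D(z_0,r/2)$. ∎

## 4. Propagation of smallness

**Proposition 5.** *Let $h_j=\alpha_j\circ f^{n_j}\circ\beta_j$ be rescaled iterates on $\Omega$. Let $Q_j$ be polynomials of degree at most $k$ that converge to a nonconstant polynomial $Q$. Suppose that, on a disc $B_0\Subset\Omega\cap\mathbb C$,*
$$\|h_j-Q_j\|_{B_0}\le e^{-T_j},\qquad T_j/n_j\to\infty .$$
*Then $h_j\to Q$ locally uniformly on $\Omega$.*

*Proof.* Put $X_j=h_j-Q_j$. We may assume that $Q_j$ is nonconstant and $X_j\not\equiv0$. Let $E_j$ be the set of $z\in\mathbb C$ such that $Q_j(z)$ is a critical value of $h_j$. Then
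$$\#E_j\le k(2d-2)n_j.$$
Fix a domain $V$ with $B_0\subset V\Subset\Omega\cap\mathbb C$. Fix $\rho_0>0$, smaller than the radius of $B_0$, such that the closed $3\rho_0$-neighbourhood $V'$ of $V$ lies in $\Omega$. The constants below do not depend on $j$.

**Step 1: crossing an annulus that misses $E_j$.** *There is $\kappa\in(0,1/4)$ with the following property. Suppose that $D(b,2r)\subset V'$ and that $E_j$ misses $\{\kappa r<|z-b|<2r\}$. Let $B\subset D(b,r)$ be a disc of radius $s\ge r/800$, and put $\omega=s\|Q_j'\|_B$. Then*
$$\|X_j\|_B\le\kappa\omega\quad\Longrightarrow\quad\|X_j\|_{D(b,r)}\le\omega.\tag{2}$$

If not, take counterexamples with $\kappa=\kappa_l\to0$. For the $l$-th one put
$$\tilde h_l(z)=\frac{h_j(b+rz)-Q_j(b)}\omega,\qquad \tilde Q_l(z)=\frac{Q_j(b+rz)-Q_j(b)}\omega .$$
The $\tilde h_l$ are rescaled iterates on $D(0,2)$, because $(\beta_j)$ is equicontinuous on $V'$. By (1), after extraction $\tilde Q_l$ tends to a nonconstant polynomial $\tilde Q$, and $\tilde h_l\to\tilde Q$ uniformly on some disc.

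Let $O$ be $D(0,2)$ with $0$ and the critical points of $\tilde Q$ removed. Let $O_0$ be the set of points of $O$ near which $\tilde h_l\to\tilde Q$ uniformly. It is open and nonempty. We show that it is closed in $O$.

Let $z_0\in O\cap\overline{O_0}$. Take a small disc $W$ centred at $\tilde Q(z_0)$, and the inverse branch $q$ of $\tilde Q$ on $W$ with $z_0\in q(W)\Subset O$. For large $l$, Rouché's theorem gives $W\subset\tilde Q_l(\{\kappa_l<|z|<2\})$. Thus $W$ contains no critical value of $\tilde h_l$.

Pick $z_1\in O_0\cap q(W)$. Near $\tilde Q(z_1)$, the maps $\tilde h_l$ have inverse branches $q_l$ that converge to $q$. These branches extend to injective meromorphic maps on $W$. By injectivity, outside a small neighbourhood of $\tilde Q(z_1)$ they omit a fixed neighbourhood of $z_1$. So they are normal on $W$, and they converge to $q$ throughout $W$. It follows that $\tilde h_l\to\tilde Q$ locally uniformly on $q(W)$, and $z_0\in O_0$.

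Hence $O_0=O$. By Lemma 4(b), $\tilde h_l-\tilde Q_l\to0$ uniformly on the unit disc. This contradicts the failure of (2).

From now on we drop the index $j$ and take it to be large.

**Step 2: a cover by $O(n)$ discs.** Call $D(b,r)$ *admissible* if $0<r\le\rho_0$ and $E$ misses $\{\kappa r<|z-b|<2r\}$. Define the 1-Lipschitz function
$$\rho(z)=\sup\{r-|z-b|:\ D(b,r)\text{ is admissible}\}.$$
It has three properties.

(i) $e^{-Cn}\le\rho\le\rho_0$.

Indeed, the annuli attached to the discs $D(z,(\kappa/2)^i\rho_0)$, for $0\le i\le\#E$, are disjoint. One of them misses $E$.

(ii) *Each $D(z,\rho(z)/2)$ lies in an admissible disc of radius at most $8\rho(z)$.*

Take an admissible $D(b,r)$ with $r-|z-b|>\rho(z)/2$. If $|z-b|\le r/2$, then $\rho(z)\ge r/2$. Otherwise $D(z,r/4)$ misses $E$. Then $D(z,r/8)$ is admissible and $\rho(z)\ge r/8$.

(iii) $\int_{V'}\rho^{-2}dA\le Cn$.

The count is of the kind used for well-separated pair decompositions [CK]. Choose nested sets $E^0\subset E^1\subset\cdots$, where $E^i$ is a maximal $2^{-i}\rho_0$-separated subset of $E$. Fix an integer $N$ with $2^N\ge18/\kappa$.

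Suppose that $r/2\le\rho(z)<r$, where $r=2^{-i}\rho_0$ and $i\ge N$. Neither $D(z,r)$ nor $D(z,4r/\kappa)$ is admissible. So there are $e,e'\in E$ with $|e-z|<2r$ and $4r<|e'-z|<8r/\kappa$. Approximating them within $r$ gives two distinct points of $E^i$ in $D(z,9r/\kappa)$. Their distance is less than $2^Nr$, so they are not both in $E^{i-N}$.

Thus $\{r/2\le\rho<r\}$ is covered by $\#(E^i\setminus E^{i-N})$ discs of radius $9r/\kappa$. It contributes at most $C\,\#(E^i\setminus E^{i-N})$ to the integral. The sum over $i$ is at most $CN\,\#E$. On the rest of $V'$ we have $\rho\ge2^{-N}\rho_0$. This proves (iii).

Take a Whitney cover of $V$ by discs $B_i=D(z_i,r_i)$, $i\ge1$, with $r_i=\rho(z_i)/100$. Each $\frac15B_i$ contributes a definite amount to the integral in (iii). So there are at most $Cn$ discs. Put $\omega_i=r_i\|Q_j'\|_{B_i}$. By (1) and (i),
$$e^{-Cn}\le\omega_i\le C.\tag{3}$$
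Call $i$ and $l$ *neighbours* if $2B_i$ meets $2B_l$. In that case $B_i\subset6B_l$, $12B_l\subset50B_i$, and $C^{-1}\le\omega_i/\omega_l\le C$.

Call $i$ *good* if $\|X\|_{B_i}\le\kappa\omega_i$, and *bad* otherwise. By (2) and (ii),
$$\|X\|_{50B_i}\le\omega_i\qquad\text{for good }i.\tag{4}$$

**Step 3: an almost subharmonic function.** Take a smooth partition of unity $(\chi_i)$ on $V$, with $\chi_i\ge0$ supported in $2B_i$, $|\nabla\chi_i|\le C/r_i$ and $|\Delta\chi_i|\le C/r_i^2$. Define
$$u=\sum_i\chi_iv_i,\qquad v_i=\begin{cases}\log|X|&\text{if $i$ is good},\\ \log\omega_i&\text{if $i$ is bad}.\end{cases}$$
By (4), each $v_i$ is subharmonic on $2B_i$. Hence, as distributions on $V$,
$$\Delta u\ge\Phi:=\sum_i\big(2\nabla\chi_i\cdot\nabla v_i+v_i\Delta\chi_i\big).$$
Note that $\Phi\in L^{3/2}(V)$, since $X$ is rational. Since $\sum\chi_i=1$, subtracting the same function from all the $v_i$ does not change $\Phi$.

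We claim that $\int_{B_l\cap V}|\Phi|\,dA\le C$ for every $l$. If all neighbours of $l$ are good, then $\Phi=0$ on $B_l\cap V$. Otherwise subtract $\log\omega_l$ from all the $v_i$. Each bad neighbour then contributes at most $C$. If there is also a good neighbour, then
$$\|X\|_{12B_l}\le C\omega_l\qquad\text{and}\qquad\|X\|_{6B_l}\ge\omega_l/C .$$
The first bound comes from (4), and the second from the bad neighbour. Lemma 2, applied to $X/(C\omega_l)$ and the disc $6B_l$, shows that each good neighbour also contributes at most $C$. This proves the claim. Summing over $l$ gives
$$\int_V|\Phi|\,dA\le Cn.\tag{5}$$

**Step 4: conclusion.** Let $R$ be the Euclidean diameter of $V$, and put
$$p(z)=\frac1{2\pi}\int_V\log\frac R{|z-\zeta|}\,|\Phi(\zeta)|\,dA(\zeta).$$
This function is continuous and nonnegative on $V$, and $\Delta(u-p)\ge0$. Off the finitely many zeros of $X$, the function $u-p$ is continuous, so it agrees there with a subharmonic function $U$ on $V$. By (3) and (4), $U\le C$.

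If $2B_i$ meets $\frac12B_0$, then $B_i\subset B_0$. Such an $i$ is good, by (3) and because $T/n\to\infty$. Thus $U\le-T$ on $\frac12B_0$.

Let $B\Subset V$ be a disc. The two-constants theorem gives $\vartheta>0$, independent of $j$, such that $U\le C-2\vartheta T$ on $\overline B$. Put $A=\{z\in\overline B:p(z)\ge\vartheta T\}$. By (5) and (K3),
$$\operatorname{cap}A\le Re^{-cT/n}\to0 .$$
At a point of $B\setminus A$ where $X\neq0$, we have $u\le C-\vartheta T<\min_i\log\omega_i$, by (3). But $u$ is a convex combination of $\log|X|$ and the numbers $\log\omega_i$. Therefore $\log|X|\le u\le C-\vartheta T$ at that point.

So $h_j\to Q$ in capacity on $B$, and locally uniformly on $B$ by Lemma 4(a). Since $V$ and $B$ were arbitrary, the convergence holds on $\Omega\cap\mathbb C$. By Lemma 4(b) it holds on $\Omega$. ∎

## 5. A reverse lemma on the logarithmic derivative

From now on $P=f^n$. For functions $F,G$ depending on $n$, write
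$$F\preceq G\quad\text{if}\quad\big\|\log^+|F/G|\big\|_2\le Cn,$$
and write $F\sim G$ if $F\preceq G\preceq F$. The relation $\preceq$ is transitive, and it is compatible with products and with sums and maxima of absolute values. By Lemma 1,
$$H'\preceq H\quad\text{uniformly over nonzero rational $H$ with }\deg H\le Cd^n.\tag{6}$$
In particular $P^{(m)}\preceq P'$ for $m\ge1$.

**Proposition 6.** *For every $m\ge2$ we have $P'\preceq P^{(m)}$, for all $n$ with $d^n\ge m$.*

*Proof.* We may assume that $n$ is large. Let $\iota(t)$ be either $t$ or $1/t$, and put
$$G(t)=t^{1-m}\,\frac{P^{(m)}}{P'}(\iota(t)).$$
By (6), $\int_{2\mathbb D}(\log^+|G|)^2dA\le Cn^2$. It suffices to prove $\int_{\mathbb D}(\log^+|1/G|)^2dA\le Cn^2$ for both choices of $\iota$.

Let $\varrho(t)$ be the supremum of the $r\ge0$ such that the number of poles plus the number of critical points of $P\circ\iota$ in $D(t,r)$, with multiplicity, is at most $3m$. This function is 1-Lipschitz and has finitely many zeros. It is bounded on $\mathbb D$ independently of large $n$. Indeed, $f^n\circ\iota$ has at least $d^n-1$ critical points in $\mathbb C$, and its critical divisor increases with $n$.

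**Claim.** *For every $c>0$ there is $M$ such that $\|G\|_{D(t,r)}\ge e^{-Mn}$ whenever $0<r\le|t|/2\le1$ and $r\ge c\varrho(t)$.*

Suppose that there are counterexamples $(n_j,t_j,r_j)$ with $M=j$. Write $\iota(t_j+r_js)=\beta_j(\tau_j(s))$ with $\beta_j$ affine, as follows. If $\iota(t)=t$, take $\tau_j=\mathrm{id}$. If $\iota(t)=1/t$, take
$$\beta_j(s)=\frac1{t_j}-\frac{r_j}{t_j^2}\,s,\qquad\tau_j(s)=\frac s{1+(r_j/t_j)s}.$$
In both cases $|\beta_j'|\le2/|t_j|$ and $\tau_j(\mathbb D)\supset\frac23\mathbb D$. After extraction, $\tau_j$ tends to a Möbius map $\tau$. The maps $s\mapsto\iota(t_j+r_js)$ are normal on $\mathbb C$, so $(\beta_j)$ is normal on $\Omega=\tau(\mathbb C)\supset\frac23\mathbb D$.

Let $h_j=\alpha_j\circ f^{n_j}\circ\beta_j$ with $\alpha_j$ affine. Then
$$|h_j^{(m)}/h_j'|\le3^{m-1}e^{-jn_j}\qquad\text{on }\tfrac23\mathbb D .$$
In particular $h_j$ has no pole there. Put $B_0=\frac12\mathbb D$, and choose $\alpha_j$ so that $h_j(0)=0$ and $\|h_j'\|_{B_0}=1$. The Taylor polynomial $Q_j$ of $h_j$ at $0$ of order $m-1$ satisfies
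$$\|h_j-Q_j\|_{B_0}+\|h_j'-Q_j'\|_{B_0}\le Ce^{-jn_j}.$$
After extraction, $Q_j$ tends to a nonconstant polynomial $Q$. By Proposition 5,
$$\alpha_j\circ f^{n_j}\circ\iota(t_j+r_js)=h_j(\tau_j(s))\longrightarrow Q(\tau(s))$$
locally uniformly on $\mathbb C$. The limit has at most $m-1$ poles and at most $2m-4$ critical points. By Hurwitz's theorem, $\varrho(t_j)/r_j\to\infty$. This contradicts $r_j\ge c\varrho(t_j)$ and proves the Claim.

Take a Whitney cover of $\mathbb D\cap\{\varrho>0\}$ by discs $B_i=D(t_i,r_i)$ with $r_i=\varepsilon\varrho(t_i)$. Here $\varepsilon$ is independent of $n$, and so small that $4B_i\subset2\mathbb D$.

The quotient $P^{(m)}/P'$ is a product of $m-1$ logarithmic derivatives. So every pole of $G$ has order at most $2m-2$. Every nonzero pole of $G$ is a pole or a critical point of $P\circ\iota$. Hence $G$ has a bounded number of poles $b$ in $4B_i$, counted with multiplicity. The function
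$$F(t)=G(t)\prod_b\frac{t-b}{8r_i}$$
is holomorphic on $4B_i$, and $|F|\le|G|$ there.

The disc $B_i$ contains a disc $D(t,2r)$ with $r\ge r_i/C$ that avoids $0$ and these poles. The Claim, applied to $D(t,r)$, gives $\|F\|_{B_i}\ge e^{-Cn}$. By subharmonicity,
$$\log\|F\|_{2B_i}\le M_i:=Cr_i^{-2}\int_{4B_i}\log^+|G|\,dA .$$
Lemma 2, applied to $e^{-M_i}F$, and the Cauchy–Schwarz inequality give
$$\int_{B_i}(\log^+|1/G|)^2dA\le Cr_i^2(n+M_i)^2\le Cn^2r_i^2+C\int_{4B_i}(\log^+|G|)^2dA .$$
Sum over $i$, using the bounded overlap of the discs $4B_i$. ∎

## 6. The first derivative

Put $k_y(x)=\log(1/[x,y])\ge0$. For critical points, the next lemma is due to Denker, Przytycki and Urbański [DPU, Lemma 2.3]; see also [HJ, Proposition 2.1]. We include a proof that covers all orbits.

**Lemma 7.** *Let $y$ be a nonperiodic point that is critical or preperiodic. There is $A$ such that every orbit $x_j=f^j(x_0)$ satisfies, for all $n$,*
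$$\sum_{j=0}^nk_y(x_j)\le A(n+1)+\max_{0\le j\le n}k_y(x_j).$$

*Proof.* We may assume that all the terms are finite.

Suppose first that $y$ is preperiodic. Choose $c>0$ with $[f^i(y),y]\ge2c$ for all $i\ge1$. If $i<l$ are consecutive times at which the orbit is within $c$ of $y$, then $L^{l-i}[x_i,y]\ge c$. So $k_y(x_i)\le(l-i)\log L+\log(1/c)$. At all other times $k_y(x_j)\le\log(1/c)$. Summing, and bounding the last visit by the maximum, gives the result.

Now let $y$ be critical. Since $f^\#\le C[\cdot,y]$, there is $L_1$ such that
$$[f(x),f(x')]\le L_1[x,x']\big([x,y]+[x,x']\big)\qquad\text{for all }x,x'.$$
Choose $A$ so large that $e^A>\max(20L_1,4)$ and no attracting periodic point lies within $4e^{-A}$ of $y$. We first prove:

$(*)$ *If $t_j\le k_y(x_j)$ and $t_j\le t_q$ for $p\le j\le q$, then $\sum_{j=p}^{q-1}t_j\le A(q-p)$.*

Suppose not. Put $s_i=\sum_{j=p}^{i-1}(t_j-A)$, and let $i\in[p,q]$ be the last index at which $s_i$ is minimal. Then $i<q$, and $s_j>s_i$ for $i<j\le q$. In particular $\varepsilon:=e^{-t_i}<e^{-A}$.

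Let $l\in(i,q]$ be the first index with $t_l\ge t_i$. For $i\le j<l$ and $[x',x_j]<4\varepsilon$, we have $\varepsilon\le e^{-t_j}$, and so
$$[f(x'),x_{j+1}]\le5L_1e^{-t_j}[x',x_j]\le\tfrac14e^{A-t_j}[x',x_j].$$
Let $B$ be the chordal disc of radius $4\varepsilon$ about $x_i$. Since $s_j>s_i$, induction shows that $f^{j-i}(B)$ lies within $\varepsilon$ of $x_j$ for $i<j\le l$. Both $x_i$ and $x_l$ are within $\varepsilon$ of $y$, so $f^{l-i}(B)\Subset B$. This produces an attracting periodic point within $4\varepsilon$ of $y$, a contradiction. Thus $(*)$ holds.

Let $q_0$ maximize $k_y(x_j)$ on $[0,n]$. Let $q_{r+1}$ maximize it on $(q_r,n]$, and continue until $n$ is reached. Applying $(*)$ on $[0,q_0]$ gives $\sum_{j<q_0}k_y(x_j)\le Aq_0$. Next apply $(*)$ on $[q_r,q_{r+1}]$, with $t_{q_r}=k_y(x_{q_{r+1}})$ and $t_j=k_y(x_j)$ for the other $j$. This gives $\sum_{q_r<j\le q_{r+1}}k_y(x_j)\le A(q_{r+1}-q_r)$. Add these inequalities. ∎

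Put $\psi=\prod_{s\in\mathcal S}[\cdot,s]$ and $\psi_0=\prod_{s\in\mathcal S_0}[\cdot,s]$. Part (b) of the next lemma is an $L^2$ form of the estimate for preimages in [O3] and [HJ].

**Lemma 8.**

(a) $P^\#\sim\psi\circ P$.

(b) *If $y\notin\mathcal S$, then $\|k_y\circ f^j\|_2\le C_yn$ for $0\le j\le n$.*

(c) *If $y$ is preperiodic but not periodic, then $\|\sum_{j=0}^nk_y\circ f^j\|_2\le C_yn$.*

*Proof.* Let $Y$ consist of the nonperiodic critical points and the point in (c). Let $Y'$ be $Y$ together with the point in (b). Put
$$S_j=\sum_{i<j}\sum_{y\in Y}k_y\circ f^i,\qquad\Lambda=\log\Big(1+\sum_{j=0}^n\sum_{y\in Y'}\frac{(f^j)^\#}{[f^j,y]}\Big).$$
By Lemma 1, $\|\Lambda\|_2\le Cn$.

Near a point of $\mathcal S$ of local degree $e$, the function $f^\#$ is comparable to $\psi^{e-1}$, and $\psi\circ f$ is comparable to $\psi^e$. Every critical point outside $\mathcal S$ belongs to $Y$. Hence $f^\#\psi/(\psi\circ f)\ge c\prod_{y\in Y}[\cdot,y]^d$ on the sphere. The chain rule and $\psi\le1$ give
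$$\log\frac{\psi\circ f^j}{(f^j)^\#}\le Cj+dS_j.\tag{7}$$
For $y\in Y'$ we have $\psi(y)>0$, so $k_y\le C+\log^+(\psi/[\cdot,y])$. Put $M_j=n+\Lambda+S_j$. Then (7) gives
$$k_y\circ f^j\le CM_j\qquad(y\in Y',\ 0\le j\le n).\tag{8}$$
In particular $M_{j+1}\le C_1M_j$ for a constant $C_1\ge1$.

Fix a point of the sphere. By Lemma 7, after at most $\#Y$ indices are discarded, the increments $M_{j+1}-M_j$ at that point add up to at most $Cn$. At the discarded indices we use $M_{j+1}\le C_1M_j$. This yields
$$M_{n+1}\le C_1^{\#Y}(M_0+Cn)\le C(n+\Lambda).$$
Hence $\|M_{n+1}\|_2\le Cn$, which proves (c). Now (8) gives (b), and (7) gives $\psi\circ P\preceq P^\#$.

Finally, $1/\psi\le C(1+\sum_{s\in\mathcal S}1/[\cdot,s])$ and $P^\#\le L^n$. So Lemma 1 gives $P^\#\preceq\psi\circ P$. ∎

We have $|P'|=P^\#[z,\infty]^2/[P,\infty]^2$. If $\infty\in\mathcal S$, then $\psi=\psi_0\cdot[\cdot,\infty]$. If $\infty\notin\mathcal S$, then $\psi=\psi_0$ and $[P,\infty]\sim1$ by (b). In both cases (a) gives the first of the relations
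$$P'\sim\frac{\psi_0\circ P}{[P,\infty]},\qquad\max(|P'|,1)\sim\frac1{[P,\infty]}.\tag{9}$$
The second follows from the first, because $\psi_0$ is bounded below near $\infty$.

## 7. Proofs of the theorems

### Proof of Theorem A

**The potentials.** Let $a\in\mathbb C$ and $H=P^{(m)}-a$. As in Nevanlinna's second main theorem, we remove the target by differentiating. By (6) and Proposition 6, with constants independent of $a$,
$$P^{(m)}\preceq P'\preceq P^{(m+1)}=H'\preceq H.$$
Since $|a|\le|H|+|P^{(m)}|$ and $|H|\le|P^{(m)}|+|a|$, we get $H\sim\max(|P'|,|a|)$, uniformly in $a$. With (9), this gives
$$\big\|\log\big(|P^{(m)}-a|\,[P,\infty]\big)\big\|_2\le Cn+\big|\log|a|\big|\qquad(a\ne0),\tag{10}$$
$$\big\|\log\big(|P^{(m)}|\,[P,\infty]/(\psi_0\circ P)\big)\big\|_2\le Cn.\tag{11}$$

**The measures.** For a signed measure $\nu$, define the seminorm
$$\|\nu\|_*=\sup\big\{|\langle\nu-\nu(\hat{\mathbb C})\mu,\phi\rangle|:\ \|\phi\|_{C^2}\le1\big\}.$$
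Then $\|dd^cv\|_*\le C\|v\|_2$. Recall that $\sigma-\mu=dd^c\xi$ with $\xi$ continuous, and that $f^*\mu=d\cdot\mu$. Recall also that $dd^c\log[h,y]=h^*\delta_y-h^*\sigma$. Therefore
$$\|(f^j)^*\sigma\|_*\le C,\qquad(f^j)^*\delta_y-d^j\mu=dd^c\big((\xi-k_y)\circ f^j\big).\tag{12}$$
Applying $dd^c$ to the function in (10) gives
$$(P^{(m)})^*\delta_a-\big((P^{(m)})^*\delta_\infty-P^*\delta_\infty\big)-P^*\sigma .$$
For (11) we get the same expression with $a=0$, minus $\sum_{s\in\mathcal S_0}(P^*\delta_s-P^*\sigma)$. So both parts of the theorem follow once we show that $\|(P^{(m)})^*\delta_\infty-P^*\delta_\infty\|_*\le Cn$.

**The poles.** Differentiating $m$ times raises the order of each finite pole by $m$. It changes the order of the pole at $\infty$ by at most $m$. Hence it suffices to prove
$$\|\Pi_n\|_*\le Cn,\qquad\text{where }\Pi_n=\sum_{z\in P^{-1}(\infty)}\delta_z\ \text{ is taken without multiplicity}.$$
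Let $\mathcal P$ be the union of the forward orbits of the critical values of $f$. It contains $\mathcal S$. If $\infty\notin\mathcal P$, then $\Pi_n=P^*\delta_\infty$, and the bound follows from (12) and Lemma 8(b).

Suppose that $\infty\in\mathcal P$, and put $\mathcal T=\mathcal P\cap\bigcup_{i\ge0}f^{-i}(\infty)$. This set is finite, since each critical orbit either is finite or visits $\infty$ at most once. Put $Y_0=f^{-1}(\mathcal T)\setminus\mathcal T$. Points of $Y_0$ lie outside $\mathcal P$, so their iterated preimages are simple and also lie outside $\mathcal P$.

The orbit of a point of $P^{-1}(\infty)\setminus\mathcal T$ meets $Y_0$ exactly once, just before it enters $\mathcal P$. Consequently
$$\Pi_n=\sum_{z\in\mathcal T\cap P^{-1}(\infty)}\delta_z+\sum_{y\in Y_0}\ \sum_{\substack{0\le j<n\\ f^{n-j}(y)=\infty}}(f^j)^*\delta_y .$$
The first sum has bounded mass. If $\infty$ is not periodic, each $y$ contributes at most one $j$, and we use (12) and Lemma 8(b). If $\infty$ is periodic, its cycle lies in $\mathcal P$. Then each $y\in Y_0$ is preperiodic but not periodic, and we use (12) and Lemma 8(c). In both cases $\|\Pi_n\|_*\le Cn$. ∎

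### Proof of Theorem B

Let $g$ be the Green function of $f$, and put $u_n=\log|P^{(m)}-a|-(d^n-m)g$. Then
$$\mathcal E_{n,m}(a,\phi)=\frac1{2\pi}\int u_n\,\Delta\phi\,dA.$$
Since $\log(1/[P,\infty])=d^ng+O(1)$ uniformly, (10) gives $\|u_n\|_2=O(n)$.

On $\mathbb C\setminus K$ we use an asymptotic formula from [OV]. There $d^{-n}\log|P|\to g$ locally uniformly, so $R_1\to2\partial_zg$, where $R_i=P^{(i)}/(d^{in}P)$. The identity $R_{i+1}=d^{-n}R_i'+R_iR_1$ then gives $R_m\to(2\partial_zg)^m$ locally uniformly. Hence
$$u_n=mn\log d+O(1)$$
locally uniformly on $\mathbb C\setminus K$, away from the discrete set of zeros of $\partial_z g$. On the interior of $K$, Cauchy's estimates show that $u_n$ is locally uniformly bounded above.

(1) Take smooth compactly supported probability densities $b_1$ and $b_2$, with $b_1$ supported in $\{z\notin K:\partial_zg\ne0\}$ and $b_2$ in the interior of $K$. The function $\phi=\log|\cdot|*(b_1-b_2)$ is smooth on $\hat{\mathbb C}$, and
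$$\mathcal E_{n,m}(a,\phi)=\int u_n(b_1-b_2)\,dA\ge mn\log d-O(1).$$

(2) By Sullivan's theorem and the classification of Fatou components, all limit functions of $(f^n)$ on the interior of $K$ are locally constant. So $P^{(m)}\to0$ and $u_n\to\log|a|$ there. Hence $u_n/n\to m\log d\cdot\mathbf 1_{\mathbb C\setminus K}$ almost everywhere. The sequence is bounded in $L^2(\sigma)$, so it converges in $L^1(\sigma)$. The formula follows, since $\int_{\mathbb C}\Delta\phi\,dA=0$. ∎

### Proof of Theorem C

By (10) with $m=1$ and $a=1$, and by (6),
$$1/[P,\infty]\preceq P'-1\preceq P-z.$$
Since $[P(z),z]=|P(z)-z|\,[P(z),\infty]\,[z,\infty]\le1$, it follows that
$$\big\|\log[f^n,\mathrm{id}]\big\|_2\le Cn.\tag{13}$$
Now $dd^c\log[P,\mathrm{id}]=\sum_{P(z)=z}\delta_z-P^*\sigma-\sigma$, where fixed points are counted with multiplicity. With (12), this proves the first assertion.

Consider a rotation domain of period $p$ on which $f^p$ has rotation number $\theta$. Linearization gives $[f^{pq},\mathrm{id}]\le C|e^{2\pi iq\theta}-1|$ on a fixed closed disc in this domain, for all $q\geq1$. Then (13) with $n=pq$ gives $|e^{2\pi iq\theta}-1|\ge e^{-Cq}$. There are finitely many rotation domains, so one constant serves for all of them. ∎
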